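# Nearly Longest Paths in Undirected Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Longest Path problem, we are given a graph on $n$ vertices and must find a simple path that is as long as possible. If the graph is undirected and the optimum is $L$, the best published polynomial-time guarantee is a path of length $\exp(\Omega(\sqrt{\log L}))$ [Gabow–Nie, ISAAC 2008]. Karger, Motwani, and Ramkumar [Algorithmica 1997] conjectured that approximating the problem within $n^{\gamma}$ is NP-hard for some $\gamma>0$.

We show that, for every fixed $\varepsilon>0$, a path of length $L^{1-\varepsilon}$ can be found in randomized quasi-polynomial time. The same holds for cycles and for paths with prescribed ends. The conjecture is therefore false, unless every problem in NP has a randomized quasi-polynomial-time algorithm.

## 1 Introduction

We study the following optimization problem.

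> **Longest Path**
> **Given:** an undirected graph $G$ on $n$ vertices, and optionally two vertices $s,t$.
> **Find:** a simple path of maximum length $L$, with ends $s,t$ if these are given.

**Longest Cycle** is defined in the same way.

Much of the work on these problems asks for a path of length at least $k$ and treats $k$ as a parameter. This version can be solved in $1.657^k\,\mathrm{poly}(n)$ time [14]. Akmal, Vassilevska Williams, Williams, and Xu [1] use it as a subroutine for finding detours, and as the benchmark for their complexity. Running times of $2^{o(k)}\mathrm{poly}(n)$ were recently reported for paths with free ends and for cycles [2]. Even with quasi-polynomial time, these algorithms handle only polylogarithmic $k$. For larger $L$, two lines of work ask how long a path can be found efficiently.

1. **Algorithms.** Color-coding finds a path of length $\Omega(\log L)$ [3]. Björklund and Husfeldt [6] obtained a superlogarithmic length, Gabow [19] a superpolylogarithmic one, and Gabow and Nie [20] length $\exp(\Omega(\sqrt{\log L}))$. Length $n^{\Omega(1/\log\log n)}$ is achievable in Hamiltonian graphs, and a fixed power of $L$ in graphs of bounded degree [15, 16]. See [18] for a recent account.

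2. **Hardness.** Karger, Motwani, and Ramkumar [21] ruled out the ratio $2^{\log^{1-\varepsilon}n}$ for every $\varepsilon>0$, unless NP has quasi-polynomial-time algorithms. They conjectured NP-hardness for some ratio $n^{\gamma}$. In directed graphs, even the ratio $n^{1-\varepsilon}$ is NP-hard [7].

These results leave room for the best ratio in undirected graphs to be $n^{\gamma}$ for any $\gamma$ between $0$ and $1$.

### Our Results

We show that, in quasi-polynomial time, the exponent can be made arbitrarily small. Here quasi-polynomial means $2^{(\log n)^{c}}$, where $c$ may depend on $\varepsilon$.

**Theorem 1.** *For every fixed $\varepsilon>0$, there is a randomized quasi-polynomial-time algorithm which, given an undirected graph with a cycle of length $L$, finds a cycle of length at least $L^{1-\varepsilon}$ with high probability.*

**Theorem 2.** *The same guarantee holds for Longest Path, with or without prescribed ends.*

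**Corollary 3.** *If approximating undirected Longest Path within $n^{\gamma}$ is NP-hard for some $\gamma>0$, then every problem in NP can be solved in randomized quasi-polynomial time.*

We do not obtain polynomial time. However, the hardness result of [21] also applies to quasi-polynomial-time algorithms. So unless NP has randomized algorithms of that speed, the ratio $n^\varepsilon$ given by Theorem 2 cannot be improved to $2^{\log^{1-\varepsilon}n}$.

Part of the proof has a purely combinatorial consequence. A graph is *$t$-tough* if deleting any vertex set $X$ leaves at most $\max(1,|X|/t)$ components. Chvátal [26] conjectured that sufficiently tough graphs are Hamiltonian, and Segal and Verstraete [24] recently found cycles of polynomial length in tough graphs.

**Theorem 4.** *For every $\varepsilon>0$ there is a $t$ such that every $t$-tough graph on $n\ge3$ vertices has a cycle of length $\Omega(n^{1-\varepsilon})$.*

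### 1.1 Organization

Section 2 fixes notation and states the results we cite. Section 3 outlines the proof. Sections 4–6 develop the subroutines, and Section 7 gives the algorithm and proves it correct. Section 8 derives the results above, and Section 9 lists open problems. Appendix A credits related techniques, and Appendix B proves one auxiliary lemma.

## 2 Preliminaries

Paths and cycles are simple, length counts edges, and *disjoint* means vertex-disjoint. Fix $\varepsilon\le1/2$ with $1/\varepsilon$ an integer, and put $\delta=\varepsilon/2$. Constants may depend on $\varepsilon$, but exponents written $O(1)$ are absolute. Even inside recursive calls, $n$ is the order of the original input, which we assume is large. Unless stated otherwise, "we can find" means in polynomial time.

**Tours.** Let $F\subseteq V(G)$, and let $\Sigma$ be a nonempty set of additional, *virtual* edges with ends in $F$. A *tour* of $(F,\Sigma)$ is a cycle $C$ of the multigraph $G[F]+\Sigma$ that contains $\Sigma$ and has at least three vertices. Its *strands* are the $|\Sigma|$ components of $C-\Sigma$. Its *segments* in a set $F'\subseteq F$ are the maximal subpaths of strands inside $F'$.

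Suppose $C$ has at least three vertices in $F'$. Replacing each stretch between consecutive segments by a virtual edge gives a tour of some $(F',\Sigma')$, the *trace* of $C$ on $F'$. Any tour of $(F',\Sigma')$ can be substituted for the trace. The result is a tour of $(F,\Sigma)$ with the same segments in every set disjoint from $F'$. The same definitions apply to a cycle of $G$ that is not contained in $F'$.

**Cited results.** An *$A$-path* has two distinct ends in $A$ and no other vertex in $A$.

**Fact A** [12, 13]. *Label the edges of a graph with vectors over $\mathbb F_2$. Given $A$ and $r$, we can find either $r$ disjoint $A$-paths with nonzero label sums, or at most $2r-2$ vertices meeting all such paths.*

**Fact B** [8]. *A cycle through $j$ specified vertices and edges can be found, if one exists, in randomized time $2^j\mathrm{poly}(n)$.*

We can also specify whole paths in Fact B, by replacing each with an edge.

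**Fact C** [17]. *Given a graph and a vertex set $T$, one can approximate within $O(\log n)$, in randomized polynomial time, the separation $(A,A')$ minimizing $|A\cap A'|/\min(|A\cap T|,|A'\cap T|)$.*

Here a separation means that $A\cup A'$ is the vertex set and no edge joins $A\setminus A'$ to $A'\setminus A$.

**Fact D** [5, 10]. *For every $r>0$, every pseudometric on $m$ points has a random partition into parts of diameter at most $r$ that splits any given ball of radius $x$ with probability $O(x\log m/r)$.*

**Fact E** [23]. *Every connected $n$-vertex graph with edge capacities has a laminar family of vertex sets, called clusters, with the following property. If, for every cluster $U$, the demand between $U$ and its complement is at most the capacity $\mathrm{cap}(U)$ of that cut, then all demands can be routed fractionally with congestion $O(\log^3n)$.*

We also use two classical bounds. A simple graph with $m$ vertices and more than $jm$ edges has a cycle longer than $2j$, for every integer $j\ge1$ (Erdős–Gallai). A multigraph with $m$ vertices and $2m$ edges has a cycle of length $O(\log 2m)$, where two parallel edges count as a cycle.

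## 3 Technical Overview

### 3.1 Previous Algorithms

The algorithms of [6, 19, 20] delete a path or cycle, recurse on the remaining components, and splice in the results. The deletion may cut the optimal solution into many pieces, of which the splicing recovers only a few. To reach $L^{1-\varepsilon}$, a step that creates $N$ subproblems has to keep about $N^{1-\varepsilon}$ of them.

### 3.2 Our Improvement

Consider the coarsest scale at which a substantial part of an optimal cycle lies in disjoint regions that it enters only polylogarithmically many times each. If there are few such regions, we guess them, recurse, and connect the answers by Fact B.

If there are many regions, we cannot guess them. But then the optimal cycle is hard to separate at all coarser scales. We show that this is witnessed by a *web*: a system of many walks, with little overlap, that visit the recursively computed paths in a common order. Because of the common order, a recursive greedy algorithm can find a web. From any web we then build one cycle that retains nearly as much length as its paths.

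This cycle does not contain the virtual edges that the calling procedure needs. Inserting it into a tour requires connectivity much larger than the number of virtual edges, which we cannot guarantee at that point. So we postpone the insertion, and return a tour that merely passes through a set of vertices to which the cycle is well connected. When the recursion finishes, we merge the postponed cycles until a small separator stops us. At some finer scale, constantly many virtual edges face much larger connectivity, and the insertions succeed.

## 4 Joining Cycles

This section turns many paths into many cycles, and many cycles into longer ones. The first lemma, proved in Appendix B, is a variant of a theorem of Bondy and Locke [9].

**Lemma 5.** *Partition a path into three consecutive nonempty subpaths $R^-,R^0,R^+$. If the graph has three disjoint paths from $R^-$ to $R^+$, we can find at most eight cycles that together contain every edge of $R^0$.*

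**Lemma 6.** *Let $Y_1,\dots,Y_N$ be disjoint paths or cycles, each with $b$ disjoint subpaths called blocks. We can find one of the following:*

* *(a) at least $bN/4$ disjoint paths, called connectors, which start in distinct blocks and end upon first reaching another $Y_j$;*
* *(b) a set $X$ with $|X|\le bN/2$, and at least $N/2$ blocks lying in distinct components of $G-X$.*

*Proof.* For each block add a *port*, a new vertex adjacent to all its vertices. Label the edges at the ports of $Y_i$ with the $i$th unit vector, and all other edges with zero. Apply Fact A to the set of ports, with $r=\lceil bN/4\rceil$. Disjoint paths give (a). Otherwise fewer than $bN/2$ ports and vertices meet all nonzero paths. At least $N/2$ of the $Y_i$ then have a block such that neither it nor its port is hit, which gives (b). ∎

The *exit* of a path from $Y$ is its last vertex on $Y$.

**Lemma 7.** *Let a path $Y$ be partitioned into consecutive blocks. Let $P_1,\dots,P_r$ be disjoint paths that start in distinct blocks and end outside $Y$. We can find one of the following:*

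* *(a) at most eight cycles that cover the edges of some block, lie in $Y\cup\bigcup P_i$, and avoid the last vertices of the $P_i$;*
* *(b) at least $r/14$ of the $P_i$ whose exits lie in distinct, pairwise nonconsecutive blocks.*

*Proof.* Say that $P_i$ *passes* a block if it meets $Y$ on both sides of that block. If three paths pass one block, Lemma 5 gives (a). Otherwise, consider the paths exiting in a given block. Each starts in that block, starts in an adjacent block, or passes an adjacent block, so there are at most $1+2+4$ of them. Keep one path per exit block, and then keep either the odd or the even blocks. ∎

Put $b_1=4000$.

**Lemma 8.** *Let $N$ disjoint paths each be partitioned into $b_1$ blocks, with at least $m$ marked edges in every block. Given outcome (a) of Lemma 6, we can find $\Omega(N/\log 2N)$ disjoint cycles, each with at least $m/8$ marked edges.*

*Proof.* Apply Lemma 7 to each path and the connectors starting on it. Cycles obtained from different paths are disjoint, so we are done if $N/8$ paths have outcome (a). Otherwise outcome (b) supplies at least $b_1N/112$ connectors. Shorten them to start at their exits.

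Split the paths into two classes so that a quarter of these connectors go from the first class to the second, and keep only those. Cut the paths of the second class into intervals containing at most $b_1$ connector ends each, using at most $N$ cuts. The first-class paths, the intervals, and the connectors form a bipartite multigraph with at most $2N$ vertices, at least $8N$ edges, and maximum degree $b_1$.

Repeatedly removing a cycle of length $O(\log 2N)$ gives $\Omega(N/\log 2N)$ disjoint cycles in this multigraph. Each lifts to a cycle of $G$ that runs between two exits of a path, and hence contains a whole block. ∎

Below, *tokens* are designated disjoint subpaths. A subgraph contains a token only if it contains all of it.

**Lemma 9.** *There is a constant $b_2$ with the following property. Given $N_0$ disjoint cycles with $w_0\ge b_2$ tokens each, we can find integers $p\ge1$ and $w^*\ge w_0$ with $pw^*=\Omega(N_0^{1-\delta/2}w_0)$, together with:*

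* *a cycle containing $w^*$ tokens;*
* *a set $X$ with $|X|\le b_2p$, and $p$ paths in distinct components of $G-X$, each containing $\lfloor w^*/b_2\rfloor$ tokens.*

*Proof.* Choose a large power of two $J$, put $j_0=64J^2+1$, and choose $b_2$ much larger still. We work in rounds. A round starts with $N$ disjoint cycles having $w$ tokens each, and forgets all other tokens. It either finishes the proof or finds

$$\text{at most } N/J \text{ disjoint cycles with } \Omega(Nw/\log J)\text{ tokens in total},\tag{1}$$

where the hidden constant is absolute.

Call a cycle *light* if it has fewer than $Jw$ tokens, and *heavy* otherwise. Suppose two light cycles are joined by $j_0$ disjoint paths whose interiors avoid all current cycles. Partition each of the two cycles into at most $8J$ arcs meeting at most $w/4$ tokens each. Two of the paths join the same pair of arcs, so we can merge the cycles and lose at most $w/2$ tokens. Do this for as long as possible. At least $Nw/2$ tokens remain, and every cycle has at least $w$.

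If heavy cycles contain $Nw/4$ tokens, we have (1). Otherwise, grouping by powers of two gives $N_1$ light cycles with at least $w_1$ tokens each, where $w\le w_1<Jw$ and $N_1w_1\ge Nw/(8\log J)$. In particular, $N\le 8N_1J\log J$. Apply Lemma 6 to these cycles, with $b_2$ blocks of $\lfloor w_1/b_2\rfloor$ tokens. In outcome (b) we finish, with $w^*=w_1$ and $p\ge N_1/2$.

In outcome (a), shorten each connector so that it joins its own cycle to another current cycle, and its interior avoids all current cycles. Choose some of the $N_1$ cycles as *sources*, so that at least $b_2N_1/16$ connectors go from a source to a non-source, and keep only those. Cut the non-sources into intervals with at most $b_2$ connector ends each. Sources and intervals form a bipartite multigraph with at most $2N$ vertices and maximum degree $b_2$. There are two cases.

* *At least half its edges have multiplicity below $j_0$.* Since $b_2$ is large, Erdős–Gallai gives a cycle through at least $J$ sources as long as half of those edges remain. Removing a cycle through $j$ sources removes at most $2jb_2$ edges. We thus cover at least $N_1/128$ sources by at most $N/J$ disjoint cycles. Lift them to $G$, using in each source the arc with more tokens.
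* *At least half its edges have multiplicity at least $j_0$.* These edges end on heavy cycles, because no merge is available. They contain a matching of size at least $N_1/64$. Using two parallel connectors, splice the better arc of each matched source into its interval. There are at most $N/J$ heavy cycles.

In both cases each source used contributes at least $w_1/2-1$ tokens, so (1) holds.

Let the cycles in (1) have $T$ tokens, and put $\bar w=TJ/(2N)$. Those with fewer than $\bar w$ tokens contain at most $T/2$. So for some $j\ge1$, those with between $2^{j-1}\bar w$ and $2^j\bar w$ tokens contain at least $T/(4j^2)$. Start the next round with these $N'$ cycles and $w'=\lceil 2^{j-1}\bar w\rceil$. For large $J$ we have $w'\ge2w$ and

$$\frac{N'(w')^{1+\delta/2}}{Nw^{1+\delta/2}}=\Omega\!\left(\frac{(2^jJ/\log J)^{\delta/2}}{j^2\log J}\right)\ge1 .$$

The process therefore ends. Since $w\le N_0w_0$, its last round has $Nw\ge N_0^{1-\delta/2}w_0$. ∎

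## 5 Anchored Cycles

### 5.1 Inserting One Path

A path with $w$ marked edges is *$a$-unbreakable* in $G$ if, for every set $Y$ of at most $a$ vertices, some component of $G-Y$ contains all but at most $w/a$ of these edges. We call this the *main component*.

**Lemma 10.** *For every $q$ there is an $a=a(q)\ge3$ with the following property. Let $C$ be a tour of $(V(G),\Sigma)$ with $|\Sigma|\le q$. Let $R$ be an $a$-unbreakable path in $G$ with $w\ge a^2$ marked edges, all of whose main components meet $C$. Then we can find a tour with at least $w/a$ marked edges.*

*Proof.* Call a subgraph *large* if it has more than $w/a$ marked edges. A large subgraph meets every main component. All blocks and cycles constructed below have a fraction of the marked edges that depends only on $q$, and all separators have size bounded in terms of $q$. We choose $a$ so that the former are large and the latter have size at most $a$.

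**Step 1: Many cycles.** Cut $R$ into many subpaths of $b_1$ nearly equally marked blocks. Outcome (b) of Lemma 6 would separate two large blocks. So Lemma 8 gives $2(3q+1)^3+2q+2$ disjoint large cycles $Z_i$.

**Step 2: Vertices to keep.** Now cut $R$ into $2q+1$ large blocks, and give each a port. Any set of at most $2q$ ports and vertices misses some block and its port, and that block lies in the main component. By Menger's theorem there are disjoint paths to $C$, one from each block. Let $\Phi$ be the set of their ends on $C$. A set of at most $q$ vertices misses some block together with its path. Hence its main component meets $\Phi$.

**Step 3: Untangling.** Starting from $C$, we apply three kinds of move, described below. Each keeps $\Sigma$ and $\Phi$ on the tour and reduces the number of its edges outside $\bigcup Z_i$. Let $C_0$ be a tour to which no move applies.

The *arcs* are the at most $3q+1$ components of $C_0-\Sigma-\Phi$. Ignore the cycles $Z_i$ that meet $\Phi$. A *contact* of $Z_i$ is a component of $Z_i\cap C_0$, and a *chord* is a subpath of $Z_i$ between consecutive contacts. Between any two contacts on one arc there is an edge outside $\bigcup Z_i$, so dropping that part of the arc makes progress.

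Suppose every remaining $Z_i$ has at least three contacts.

The first move replaces part of an arc by a chord joining two contacts on that arc. So every chord joins different arcs.

The second move applies when two chords $xy$ and $x'y'$ join the same two arcs, have ends in four different contacts, and occur in the cyclic order $x,x',y,y'$. It replaces the stretches from $x$ to $x'$ and from $y$ to $y'$ by the chords. So no such chords cross. A cycle drawn between two parallel lines always has a crossing, so the contacts of $Z_i$ cannot alternate between just two arcs. Thus each $Z_i$ has three consecutive contacts on three different arcs.

By pigeonhole, three cycles $Z_1,Z_2,Z_3$ have such contacts on the same arcs $A,A',A''$, with the middle contact on $A'$. Orient $C_0$ so that it visits these arcs in this order. As chords do not cross, we may assume that the three cycles occur in the order $1,2,3$ on $A$ and $A''$, and in the order $3,2,1$ on $A'$. The third move forms the following tour:

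1. Take the chord of $Z_1$ from $A$ to $A'$, and follow $C_0$ to the chord of $Z_2$ on $A''$.
2. Follow $Z_2$ back through its contact on $A'$ to $A$.
3. Follow $C_0$ to the chord of $Z_3$ from $A'$ to $A''$, and take it.
4. Follow $C_0$ to the starting point.

This keeps $\Sigma$ and $\Phi$ and drops part of $A$ between two contacts, a contradiction.

So some $Z_i$ has at most two contacts. Either a contact has a quarter of its marked edges, and we return $C_0$, or $Z_i$ contains a large path $P$ disjoint from $C_0$.

**Step 4: Attaching.** Cut $P$ into $14(q+2)$ large blocks followed by a large subpath $P'$. As in Step 2, there are disjoint paths to $P'$, one from each block. Stop each at its first vertex in $C_0\cup P'$, and apply Lemma 7.

Outcome (a) gives a large cycle disjoint from $C_0$. In outcome (b), two of the paths end on the same strand, or both end on $P'$. Joining their exits along $P$ gives a path that contains a block. If it ends on a strand, we splice it in and are done. If it ends on $P'$, we again get a large cycle disjoint from $C_0$.

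By Step 2, no set of $q$ vertices separates a large cycle from $\Phi$. So there are $q+1$ disjoint paths from this cycle to $C_0$, and two end on the same strand. Use them to splice in the better arc of the cycle. ∎

### 5.2 Collecting Many Cycles

Let $\tau,\sigma,B$ be positive integers. An *anchored cycle of value $\ell$* is a triple $(F,Z,S)$. Here $S\subseteq F\subseteq V(G)$, $|S|\le\sigma$, and $Z$ is a cycle of $G[F]$ with $B^2$ tokens, each of length at least $\ell\ge1$. We require that, for every $X$,

$$\text{at most }|X|/\tau\text{ components of }G[F]-X\text{ contain a token and avoid }S.\tag{2}$$

**Lemma 11.** *Let $\tau$ and $B/\sigma$ be sufficiently large constants. Suppose we are given a cycle $C$ of $G$ and $N$ anchored cycles $(F_i,Z_i,S_i)$ of value at least $\ell$, with the $F_i$ disjoint and every $S_i\subseteq V(C)$. Then we can find a cycle of length $\Omega(N^{1-\delta}\ell)$.*

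*Proof.* Group the tokens of each $Z_i$ into $B$ subpaths of $B$ tokens, and apply Lemma 9 with these groups as its tokens. If $p=1$, return the cycle it finds. Otherwise add a vertex of $C$ to $X$, sacrificing one component. We obtain a set $X_0$ and $p_0=p-1$ paths in distinct components of $G-X_0$. Each path has $w_0=B\lfloor w^*/b_2\rfloor$ tokens, forming whole groups, and

$$p_0w_0=\Omega(N^{1-\delta/2}B^2),\qquad |X_0|\le q_0p_0\quad\text{for }q_0=2b_2+1.$$

Forget all other tokens, and mark $\ell$ edges in each remaining one. Let $S$ be the union of the $S_i$ whose cycles still have a token. Each such cycle has a whole group, so $|S|\le\sigma p_0w_0/B$. Since the $F_i$ are disjoint, (2) gives, for every $X$,

$$\text{at most }|X|/\tau\text{ components of }G-X\text{ contain a token and avoid }S.\tag{3}$$

Define constants $a_j=a(4q_j)$ and $q_{j+1}=2q_j+a_j$ for $j\le r=\lceil2/\delta\rceil+1$. Put $w_{\min}=10\max_{j\le r}a_j^2$ and $\rho=4(NB^2)^{\delta/2}$.

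At stage $j$ we have a set $X_j\supseteq X_0$ with $|X_j|\le q_jp_j$, and $p_j$ paths with $w_j\ge1$ tokens each, in distinct components of $G-X_j$. We maintain $p_jw_j=\Omega(p_0w_0)$. By (3), $p_j\le|S|+q_jp_j/\tau$, and hence $p_j\le2|S|$. It follows that

$$w_j=\Omega(B/\sigma)\ge4w_{\min}.\tag{4}$$

Write $a=a_j$, and put $w'=\max(w_{\min},\lfloor w_j/\rho\rfloor)$ and $w_{j+1}=\lfloor w'/(10a^2)\rfloor$.

Treat each of the $p_j$ components separately, and let $R$ be its path. While some surviving subpath of $R$ with exactly $w'$ tokens is not $a$-unbreakable in the remaining graph, delete a set $Y$ of at most $a$ vertices that shows this.

Such a deletion leaves at most $a+1$ pieces of the subpath. The pieces with fewer than $w_{j+1}$ tokens, together with the edges at $Y$, hold at most $2(a+1)w_{j+1}\ell+2a<w'\ell/a$ marked edges. The other pieces therefore lie in at least two components. So each deletion increases the number of components containing a subpath of $R$ with $w_{j+1}$ tokens.

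**Case 1: In at least half the components, an unbreakable subpath survives.** It is also unbreakable in its original component of $G-X_j$. At most $p_j/4$ components contain more than $4q_j$ segments of $C$.

Consider the components in which some set $Y$ of at most $a$ vertices has a main component missing $C$. Such a main component contains a token. Applying (3) to the union of $X_j$ and these sets $Y$ shows that there are at most $(q_j+a)p_j/\tau\le p_j/8$ of them.

So Lemma 10 applies to the trace of $C$ on each of at least $p_j/8$ components. Substitute its outputs one at a time. The resulting cycle has length at least $p_jw'\ell/(8a)=\Omega(p_0w_0\ell/\rho)=\Omega(N^{1-\delta}\ell)$.

**Case 2: In at least half the components, no subpath with $w'$ tokens survives.** Since $w'\le w_j/4$, each of these needed at least $w_j/(2aw')$ deletions. Add these deletions to $X_j$ to form $X_{j+1}$. Let $p_{j+1}$ count the resulting components that contain a subpath with $w_{j+1}$ tokens. It exceeds the number of deletions and is at least $p_j/2$. Thus $|X_{j+1}|\le q_{j+1}p_{j+1}$ and $p_{j+1}w_{j+1}=\Omega(p_jw_j)$, and we go to stage $j+1$.

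Since $w_0\le NB^2$, Case 2 cannot occur $r$ times without violating (4). ∎

## 6 Webs

Fix the constant $\tau\ge2\max(b_1,b_2)$ for Lemma 11. Choose the following integers in order, each with a sufficiently large constant factor or constant $c$:

$$\Delta=\Theta(\log^{10}n),\quad D=(40\tau\Delta)^2,\quad \kappa=\Theta(D^6),\quad Q=\Theta(\kappa\log^3n),\quad K=Q^{c/\varepsilon},$$

$$K'=\Theta(K\log^2n),\quad \sigma=\kappa K'+2Q,\quad B=\Theta(\sigma),\quad M=B^{c/\varepsilon}.$$

All of them are polylogarithmic in $n$.

Fix $(F,\Sigma)$ with $|\Sigma|\le Q$. A *web* has a sequence of *gadgets*. Each gadget consists of:

* a *bar*, which is a path of length $\ell\ge1$ in $G[F]$;
* for each *color* $t\in\{1,\dots,\kappa\}$, an *ear*, which is a path in $G[F]$ containing the bar.

The *pins* of a gadget are the two ends of its bar, which have no color, and the two ends of each ear, which have the color of the ear. Different pins may sit at the same vertex. Pins are joined by *legs*, which are paths in $G[F]+\Sigma$, in two ways.

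* The pins of each gadget are ordered in a *row*, with a leg between consecutive pins. One of these legs is the bar.
* The pins of each color are partitioned into $K'$ *threads*, some possibly empty. A thread begins at a *start vertex* and lists its pins in the order of their gadgets, with a leg between consecutive entries.

Let $S$ consist of the start vertices and the ends of $\Sigma$, so that $|S|\le\sigma$. Ears have weight $1/\kappa$, legs of positive length have weight $1$, and legs of length zero are ignored. The *load* of a vertex is the total weight of the ears and legs containing it.

### 6.1 From a Web to an Anchored Cycle

**Lemma 12.** *Suppose a web has all loads at most $\Delta$, and $N$ of its bars are pairwise disjoint, where $N$ exceeds a suitable absolute power of $B$. Then we can find an anchored cycle $(F,Z,S)$ of value $N^{1-\delta}\ell/B^{O(1)}$.*

*Proof.* Call a subgraph *crowded* if it meets ears and legs of total weight at least $D$.

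**Step 1: For every $X$, at most $|X|/(2\tau)$ components of $G[F]-X$ are crowded and avoid $S$.**

A path can leave such a component only by an edge to $X$, since $S$ contains the ends of $\Sigma$. Put $x=\sqrt D/10$. We claim that the paths leaving the component have weight at least $x$.

Suppose not. Then paths of weight at least $D/2$ lie entirely inside. Each ends at a pin, and the paths ending at one pin have weight at most $5$. So the component contains at least $D/10$ pins.

Every color with a pin inside has a leg that leaves, because threads begin in $S$. So fewer than $x<\kappa$ colors occur, and no row is entirely inside. Every row with a pin inside therefore has a leg that leaves, so fewer than $x$ rows occur. There are then at most $2x(x+1)<D/10$ pins inside, a contradiction.

Summed over all components, the leaving weight is at most $2\Delta|X|$. This gives the bound $2\Delta|X|/x=|X|/(2\tau)$.

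**Step 2: Crowded paths.** Put $b_3=64\tau b_1b_2$ and $m=\lceil\ell/(6b_3)\rceil$. A *brick* is a crowded path of length at least $m$. We find $N/\kappa^{O(1)}$ disjoint paths in $G[F]$, each containing $b_3$ disjoint bricks.

First suppose $\ell\ge4b_3$. Cut each of the $N$ bars into $b_3$ disjoint subpaths of length at least $\ell/(2b_3)$. If these are all crowded for half the bars, we are done. Otherwise choose an uncrowded subpath $\gamma_i$ in each of $N/2$ bars. Each $\gamma_i$ meets ears of fewer than $\kappa D$ gadgets. So we can keep $N'=\Omega(N/(\kappa D))$ gadgets such that no ear of one meets the $\gamma_i$ of another. All legs of the web are retained.

Reroute each leg inside its union with the kept $\gamma_i$ that it meets, using as few edges outside the $\gamma_i$ as possible. Each leg now meets each $\gamma_i$ in at most one subpath, and every vertex lies on at most $D$ legs. The ends of these subpaths cut $\gamma_i$ into at most $2D+1$ parts. Replace the longest part by a single *special edge*, deleting its interior. Call the resulting graph $G^\circ$. The rerouted legs survive in $G^\circ+\Sigma$, and the kept ears survive in $G^\circ$.

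If instead $\ell<4b_3$, let $G^\circ=G[F]$ and $N'=N$, and declare one edge of each bar special.

In either case, a path of $G^\circ$ with $D$ special edges expands to a brick, since it meets $D$ bars and has length at least $m$. It remains to find many disjoint paths with $j=b_3D$ special edges each.

*Attaching special edges to few paths.* Designate one end of each special edge, and put $\phi=\kappa^2\Delta$. In a depth-first search forest of $G^\circ$, let $A$ be the set of vertices whose subtrees have at least $\phi$ designated vertices. Then $A$ is the union of at most $N'/\phi$ disjoint paths, and each component of $G^\circ-A$ has fewer than $\phi$ designated vertices.

Call an $A$-path containing a special edge a *link*. Label the special edges with distinct unit vectors and the other edges with zero. Fact A gives $\nu$ disjoint links and a set $X$ of at most $2\nu$ vertices meeting all links.

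A *pocket* is a connected set in $G^\circ-X$ that avoids $A$ and has at most one outside neighbor in $G^\circ-X$. Maximal pockets are disjoint: if two pockets intersect and neither contains the other, each contains the other's neighbor, so their union is a pocket. A pocket meets at most $\phi$ special edges.

Consider a kept gadget whose ears avoid $X$. In $G^\circ-X$ there are no two disjoint paths from the ends of its special edge to $A$. So some maximal pocket contains an end of that edge. Each ear passes through the edge and visits the pocket's neighbor at most once, so it has an end in the pocket. The pocket thus contains a pin of every color.

If this pocket avoids $S$, then at least $\kappa$ legs leave it, of which at least $\kappa-D\ge\kappa/2$ leave by an edge to $X$. There are at most $4D|X|/\kappa$ such pockets. Also, at most $\kappa\Delta|X|$ gadgets have an ear meeting $X$. Therefore

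$$N'\le\kappa\Delta|X|+\phi\,(\sigma+4D|X|/\kappa)\le\phi\sigma+5D\phi|X|/\kappa .$$

Since $N'\ge2\phi\sigma$, we get $\nu\ge dN'/\phi$, where $d=\lfloor\kappa/(20D)\rfloor$. By the choice of $\kappa$, we have $d>12j(2j)^4$.

*Chaining the links.* Cut the paths covering $A$ into at most $3\nu/d$ intervals, each with at most $d$ ends of our $\nu$ links. While half the links have both ends in unused intervals, we extract a path through $j$ of them as follows.

* Suppose $(2j)^4$ of these links join the same two intervals. By Erdős–Szekeres, $j$ of them occur in the same or in opposite order on both intervals, and a zigzag path uses all of these.
* Suppose $(2j)^4$ of them have both ends on one interval. If $4j^2$ have pairwise disjoint spans, use them in series. Otherwise $4j^2$ spans share a vertex. Cut the interval next to that vertex, and use a zigzag again.
* Otherwise, Erdős–Gallai gives a path with $j$ edges in the simple graph that the links form on the unused intervals. It lifts to $G^\circ$.

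Each extraction uses at most $j+1$ intervals and so removes at most $(j+1)d$ links. We obtain at least $\nu/(2(j+1)d)=N/\kappa^{O(1)}$ disjoint paths, as required.

**Step 3: Merging.** Mark $m$ edges in each brick, and put $\mu=4\tau m$. A component of $G[F]-X$ with $\mu$ marked edges meets at least $4\tau$ bricks. It either contains a whole brick, and is crowded, or sends at least $4\tau$ brick edges to $X$. With Step 1, this shows that

$$\text{at most }|X|/\tau\text{ components of }G[F]-X\text{ have }\mu\text{ marked edges and avoid }S.\tag{5}$$

Partition each path from Step 2 into $b_1$ blocks with $16b_2\mu$ marked edges each. There are more than $4\sigma$ paths and $\tau\ge2b_1$, so (5) excludes outcome (b) of Lemma 6. Lemma 8 now gives $N/\kappa^{O(1)}$ disjoint cycles. On each, choose $b_2$ tokens with $\mu$ marked edges each.

Apply Lemma 9. By (5), $p\le\sigma+b_2p/\tau$, so $p\le2\sigma$. The cycle it returns therefore has $N^{1-\delta/2}/B^{O(1)}\ge B^2$ tokens. Group them into $B^2$ subpaths with equally many tokens, and take these as the tokens of $Z$. Property (2) follows from (5). ∎

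### 6.2 Finding a Web

Suppose we have a list of candidate bars of length $\ell$, each assigned to a *bin*. If $\ell>1$, the bins are disjoint vertex sets and each candidate lies in its bin. If $\ell=1$, each edge is its own bin.

**Lemma 13.** *Suppose there is a web with given start vertices and $N\le n$ gadgets, whose bars are candidates from distinct bins and whose loads are at most $\Delta_0=O(\log^8n)$. Then we can find a web with these start vertices, loads at most $\Delta$, and at least $N/(2\Delta)$ pairwise disjoint bars. The time is quasi-polynomial in $n$ times the length of the list.*

*Proof.* A *state* records the current last vertex of every thread. To build $j>1$ gadgets leading from one state to another, choose a middle state and build both halves. To build one gadget, choose its bar, its pins, the order of its row, and the threads receiving its pins, consistently with the two states. Then choose each leg and each ear separately. At the root, choose the final state.

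This describes a tree of height $h=O(\log n)$. At a *choice node* one child must be solved, and at a *product node* all children must be solved. Its size is within the stated time bound. The *resources* are the vertices and the bins. One leaf of each gadget puts load $1$ on the bin of its bar.

Put $\eta=1/(2h\Delta_0)$. Given positive prices $\pi$ on the resources, define the *cost* of a partial solution with load vector $y$ as

$$\sum_v\pi_v\big((1+\eta)^{y_v}-1\big).$$

We solve a node at given prices as follows.

* At a leaf, take the cheapest option. This is a shortest-path problem for a leg. For an ear, it is a minimum-cost flow problem: find two disjoint paths from the ends of the bar to the two pins.
* At a choice node, solve every child and keep the cheapest result.
* At a product node, solve the children in order. After each, multiply the price of every resource by $1+\eta$ raised to the load just added.

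Consider a node of height $i$ used by the promised web, and let $y^*$ be that web's load vector below the node. We claim that, at any prices,

$$(1-i\eta\Delta_0)\cdot\mathrm{cost}\le\eta\langle\pi,y^*\rangle .$$

At leaves this follows from $(1+\eta)^y-1\le\eta y$ for $0\le y\le1$. At choice nodes it is inherited. At a product node the costs of the children add up, and all intermediate prices are at most the final prices $\pi'$. By induction,

$$(1-(i-1)\eta\Delta_0)\cdot\mathrm{cost}\le\eta\langle\pi',y^*\rangle\le\eta\langle\pi,y^*\rangle+\eta\Delta_0\cdot\mathrm{cost},$$

which proves the claim.

Start with all prices equal to $1$. The cost at the root is then $O(n^2)$, so every load is $O(\eta^{-1}\log n)\le\Delta$. If $\ell>1$, keep one bar from each bin used. If $\ell=1$, each bar meets fewer than $2\Delta$ others, and we choose greedily. ∎

## 7 Cycle Algorithm

We first specify the subgraphs on which we recurse. The construction is the vertex expander hierarchy of Long, Pettie, and Saranurak [22].

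**Lemma 14.** *In a connected graph $H$ we can find, in randomized polynomial time, a set $T$ such that:*

* *every component of $H-T$ has at most $|V(H)|/2$ vertices;*
* *for every $Y$, all but $O(|Y|\log n)$ vertices of $T$ lie in one component of $H-Y$.*

*Proof.* Start with $T=V(H)$. Suppose Fact C returns a separation $(A,A')$ of ratio below $1$, where $|A\setminus A'|\le|V(H)|/2$. Replace $T$ by the smaller set $(T\setminus A)\cup(A\cap A')$, which still has the first property, and repeat.

At the end, all separations have ratio $\Omega(1/\log n)$. Suppose each component of $H-Y$ has at most $t$ vertices of $T$. Then the components can be split into two groups with at least $(|T|-|Y|-t)/2$ such vertices each. Hence $|T|-t=O(|Y|\log n)$. ∎

Given $F$, the *cells* of level $0$ are the components of $G[F]$. The *core* of a cell is the set given by Lemma 14. The components left after deleting the core are cells of the next level. There are at most $h=\log_2n+1$ levels, and the cores partition $F$.

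A *region* of a cell $H$ is a component of $H-Y$, for some $Y$ with $|Y|\le Q$, that has at most $|F|/2$ vertices. There are $n^{O(Q)}$ regions.

A *plan* for $(F,\Sigma)$ is a tour $C$ together with anchored cycles $(F_i,Z_i,S_i)$, where the $F_i$ are disjoint subsets of $F$ and every $S_i\subseteq V(C)$. If their values are $\ell_i$, the *score* of the plan is

$$|V(C)|+\sum_i\big\lceil\ell_i^{1/(1-\delta)}\big\rceil .$$

> **Algorithm 1.** $\mathrm{Explore}(G,F,\Sigma)$
>
> 1. Find a tour by Fact B, and record it as a plan. If there is none, fail.
> 2. Compute the cells and regions of $G[F]$.
> 3. *Few regions.* For every family of at most $M$ disjoint regions $F_i$, and all sets $\Sigma_i$ of at most $Q$ virtual edges on them, call $\mathrm{Explore}(G,F_i,\Sigma_i)$. Use Fact B to look for a tour of $(F,\Sigma)$ containing all strands of the returned tours. Record it together with all returned anchored cycles.
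> 4. *Many regions.* For every region $F'$ and every set $\Sigma'$ of at most $Q$ virtual edges on it, call $\mathrm{LongCycle}$ on each 2-connected component of $G[F']+\Sigma'$, with parallel edges merged. Then, for every level, all $\ell,N\le n$, and all start vertices:
>    * If $\ell=1$, the candidates are the edges of $G[F]$. Otherwise they are the length-$\ell$ paths of $G$ contained in cycles returned for regions of this level, and the bins are the cells of this level.
>    * Run Lemma 13. If its output meets the hypotheses of Lemma 12, compute an anchored cycle $(F,Z,S)$.
>    * Use Fact B to look for a tour through $S$, and record the resulting plan.
> 5. Return a recorded plan of maximum score.
>
> **Algorithm 2.** $\mathrm{LongCycle}(G)$
>
> 1. For each edge $e$, call $\mathrm{Explore}(G,V(G),\Sigma)$, where $\Sigma$ is a virtual copy of $e$. Regard the returned tour as a cycle of $G$.
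> 2. For each returned plan and each power of two $\ell\le n$, apply Lemma 11 to its anchored cycles of value at least $\ell$.
> 3. Return the longest cycle obtained.

### 7.1 Correctness

Assume that all randomized subroutines succeed. Let $g=\Theta(\log n)$, with a large constant factor, and define

$$f(W)=\frac{W^{1-\varepsilon}}{gM^2}.$$

**Theorem 15.** *If $|\Sigma|\le Q$ and $(F,\Sigma)$ has a tour with $W$ vertices, then $\mathrm{Explore}$ returns a plan of score at least $(g f(W))^{1/(1-\delta)}$. If $G$ has a cycle of length $W$, then $\mathrm{LongCycle}$ returns a cycle of length at least $f(W)$.*

*Proof.* We use induction on the number of vertices of $F$ or $G$.

The second statement follows from the first with $F=V(G)$. We may assume $f(W)>1$. If the tour provides half the score, it is long enough. Otherwise, for some power of two $\ell$, there are $N$ anchored cycles of value at least $\ell$ with $N\ell^{1/(1-\delta)}\ge(gf(W))^{1/(1-\delta)}/O(\log n)$. Lemma 11 then gives length $gf(W)/O(\log n)\ge f(W)$.

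For the first statement, fix a tour $C$ with $W$ vertices. If $W\le M^2$, step 1 suffices, so assume $W>M^2$.

**Claim 16.** *There are disjoint sets $F_1,\dots,F_N$, vertices $z_i\in F_i\cap V(C)$, and a number $\lambda$ such that:*

1. *$N\ge K/O(\log^2n)$ and $N\lambda\ge W/O(Q\log^2n)$.*
2. *$C$ has at most $Q$ segments in $F_i$, and the one containing $z_i$ has at least $\lambda$ vertices.*
3. *Either the $F_i$ are regions of distinct cells of one level and $\lambda\ge3$, or they are single vertices, $\lambda=1$, and $N>M$.*
4. *For every $X$, some $K+|X|h/\kappa$ or fewer components of $G[F]-X$ contain all but at most $7Q(|X|+Q)$ of the $z_i$.*

*Proof.* Initially all vertices of $C$ are *live*. For a power of two $s\le W/K$, an *$s$-step* takes a set $X$ and a nonempty family of at least $|X|/\kappa$ components of $G[F]-X$, each having at least $s$ and fewer than $2s$ live vertices. It kills those vertices and leaves the graph unchanged. Repeatedly perform a step with the largest possible $s$, until half of $V(C)$ is dead or no step is available.

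In the first case, choose $s$ such that the set $\Omega'$ killed by $s$-steps has size at least $W/(2h)$. Let $\Omega\supseteq\Omega'$ be the live set just before the first $s$-step. In the second case, put $s=1$ and let $\Omega=\Omega'$ be the final live set.

No step larger than $s$ is available for $\Omega$. So for every $X$, at most $K+|X|h/\kappa$ components of $G[F]-X$ have $2s$ or more vertices of $\Omega$.

We will choose each $z_i$ on a subpath of a strand that lies in $F_i$ and has at least $s/(3Q)$ vertices of $\Omega$. This implies item 4. Indeed, $X$ meets at most $|X|$ of these subpaths, at most $|X|+Q$ components meet $C$, and a component with fewer than $2s$ vertices of $\Omega$ contains at most $6Q$ of the subpaths.

If $s<3Q$, take the $F_i$ to be the single vertices of $\Omega'$. So assume $s\ge3Q$, and put $N_0=|\Omega'|/s\ge K/(2h)$. Let $X$ be the union of the sets used in $s$-steps, so that $|X|\le\kappa N_0$. Every component of $G[F]-X$ has fewer than $2s$ vertices of $\Omega'$, since the first $s$-step that kills one of them kills them all.

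For each cell $H$, let its *giant* be the component of $H-X$ given by Lemma 14, or the empty set if there is none. Let $X'$ consist of $X$ and, for every cell, the core vertices outside its giant. Each vertex lies in at most $h$ cells, so

$$|X'|+Q\le yN_0\quad\text{for some }y=O(\kappa\log^2n),\ y\ge\kappa .$$

By the choice of $Q$, we have $Q\ge16hy$.

Intersecting giants are nested, and every vertex outside $X'$ lies in a giant. Moreover, every outside neighbor of a maximal giant belongs to $X'$. A neighbor in the same cell belongs to $X$. Any other neighbor is in the core of a larger cell, and if it were in that cell's giant, our giant would not be maximal.

The graph $C-\Sigma-X'$ consists of at most $yN_0$ paths. Since $s\ge4y$, at least half of $\Omega'$ lies on paths that have at least $s/(4y)\ge s/Q$ vertices of $\Omega'$. Each such path lies in one maximal giant, and each giant has fewer than $2s$ vertices of $\Omega'$. So at least $N_0/4$ maximal giants contain such a path, and at least $N_0/(4h)$ of them come from cells of one level.

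Each segment of $C$ in these giants is followed by an edge of $\Sigma$ or a vertex of $X'$, so there are at most $yN_0$ segments in total. Discard the giants with more than $Q$ segments, those whose cells have more than $Q$ vertices of $X$, and the at most one giant with more than $|F|/2$ vertices. At least $N_0/(8h)-1$ regions remain. Take these as the $F_i$, with $\lambda=s/Q$. ◁

**Case 1: Few regions ($N\le M$).**

Process the regions in order. In each, replace the trace of the current tour by the tour that $\mathrm{Explore}$ returns for the same virtual edges. Earlier replacements do not change the segments in later regions, so every trace has at most $Q$ virtual edges and at least $\lambda$ vertices. The final tour contains all the returned strands.

Step 3 tries these regions and virtual edges, and hence records a plan of score at least $N(gf(\lambda))^{1/(1-\delta)}$. Since $(1-\varepsilon)/(1-\delta)\le1-\delta$, item 1 shows that this is at least

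$$\frac{N^{\delta}}{O(Q\log^2n)}\,(gf(W))^{1/(1-\delta)}.$$

The first factor is at least $1$ by the choice of $K$.

**Case 2: Many regions ($N>M$).**

Put $\theta=1/(30\kappa Q)$ and $R=Q^4$. Cut the strands of $C$ into consecutive disjoint *pieces*, each containing exactly $R$ of the $z_i$, and discard a remainder on each strand.

**Claim 17.** *There is a random subgraph of $G[F]$ which always has at most $K'$ components and meets all but at most $\theta N/R$ pieces, and in which every vertex has expected degree $O(\log^3n)/\kappa$.*

*Proof.* By the minimax theorem, it suffices to find, for any prices $\pi_v\ge0$ summing to $1$, one such subgraph with $\sum_v\pi_v\deg(v)=O(\log^3n)/\kappa$. This sum is its total length when each edge $uv$ has length $\pi_u+\pi_v$.

Place a point on each edge $uv$ at distance $\pi_u$ from $u$, and apply Fact D with diameter $r$. Let $X_r$ contain the vertices $v$ whose ball of radius $\pi_v$ is split. For some outcome, $|X_r|=O(\log n/r)$. Adjacent vertices outside $X_r$ are in the same part. So any two vertices in a component of $G[F]-X_r$ are within distance $r$.

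Use the scales $r=r_0,2r_0,4r_0,\dots$ up to $1/(\kappa K)$, where $r_0=\Theta(Q\log n/(\theta N))$. As $N>M$, there is at least one scale, and there are $O(\log n)$ of them. Call $z_i$ *good* if, at every scale, it lies in one of the components that item 4 selects for $X_r$. The number of $z_i$ that are not good is

$$O(Q\log n/r_0+Q^2\log n)\le\theta N.$$

In each selected component containing a good vertex, choose one as its representative. By shortest paths, join every representative below the last scale to the representative of its component at the next scale. Also join one good vertex from each piece that has one to its representative at scale $r_0$.

The last scale has $O(K\log^2n)\le K'$ representatives, which bounds the number of components. The total length is at most

$$\frac{Nr_0}{R}+\sum_r2r\left(K+\frac{O(\log^2n)}{\kappa r}\right)=\frac{O(\log^3n)}{\kappa}.\qquad◁$$

Put $\ell=\lceil f(\lambda)/(8Q)\rceil$.

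**Claim 18.** *For some level, there is a web with $N/Q^{O(1)}$ gadgets whose bars are candidates of length $\ell$ from distinct bins, whose start vertices lie on $C$, and whose loads are $O(\log^8n)$.*

*Proof.* We construct the gadgets first and the threads afterwards.

*Bars.* Group the pieces into disjoint *windows*, each consisting of $4Q+3$ consecutive pieces of a strand. There are at least $N/(8QR)$ windows. For each, pick some $z_i$ in its middle piece. Every segment in $F_i$ meets at most two pieces, because it contains no other $z_j$. So on each side of the middle piece, the window has a piece disjoint from $F_i$. Choose one on each side, and call these the *tails*.

We construct a path $P_i$, inside the union of the window and $G[F_i]$, that begins with one tail, ends with the other, and contains a candidate bar between them. If $\ell=1$, use the window between and including its tails, with any edge of the middle piece as the bar.

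If $\ell>1$, then $F_i$ is a region. Close the part of the window between the tails into a cycle, using a new edge $e$ between the inner ends of the tails. Its trace on $F_i$ has at least $\lambda$ vertices and at most $Q$ virtual edges. By induction, step 4 finds a cycle $Z$ of length at least $f(\lambda)>8Q$ in the 2-connected component containing this trace.

Expand the virtual edges into the stretches they represent. Now $Z$ and $e$ lie in one 2-connected graph. Either $Z$ contains $e$, or two disjoint paths join the ends of $e$ to $Z$. In both cases, some cycle through $e$ contains an arc of $Z$ with at least half of its originally nonvirtual edges. These edges form at most $Q+1$ runs. So one run has at least $(f(\lambda)-Q)/(2Q+2)\ge f(\lambda)/(8Q)$ edges, and contains a candidate bar. Delete $e$ and add the tails to obtain $P_i$.

*Ears and rows.* Draw $\kappa$ independent subgraphs $H_1,\dots,H_\kappa$ from Claim 17. Together they miss at most $\kappa\theta N/R$ pieces. So in at least $N/(15QR)$ windows, both tails meet every $H_t$. Keep each such window independently with probability $1/\kappa$.

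In a kept window, the pins of color $t$ are a vertex of $H_t$ in each tail. The ears and the row legs are subpaths of $P_i$, with the row ordered along $P_i$. Each vertex lies on at most two paths $P_i$, so these contribute load $O(1)$.

*Threads.* Give each edge of $G[F]+\Sigma$ a capacity equal to $\kappa$ times its probability in Claim 17, plus $1$ if it lies on $C$. The total capacity at each vertex is $O(\log^3n)$. Apply Fact E to the positive-capacity component containing $C$. Its $O(n)$ clusters do not depend on our random choices.

We need only consider clusters $U$ that separate vertices of $C$, and these have $\mathrm{cap}(U)\ge1$. The expected number of $H_t$ with an edge leaving $U$ is at most $\mathrm{cap}(U)$. Also, $U$ splits at most $\mathrm{cap}(U)$ windows. By Chernoff bounds, we can fix the random choices so that $N/Q^{O(1)}$ windows are kept and, for every such $U$:

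* at most $\min\{\kappa,\,O(\mathrm{cap}(U)\log n)\}$ of the $H_t$ have an edge leaving $U$;
* $U$ splits $O(\mathrm{cap}(U)/\kappa+\log n)$ kept windows.

Order the vertices so that every cluster is an interval, and order the gadgets by their vertices $z_i$. Put two pins of color $t$ in the same thread unless they are separated by a cluster that no edge of $H_t$ leaves. Pins in one component of $H_t$ stay together, so each color has at most $K'$ threads. Start each thread at its first pin, and start empty threads anywhere on $C$.

If no edge of $H_t$ leaves $U$, then no thread of color $t$ has pins on both sides of $U$. Otherwise at most one does. Indeed, by laminarity, among the clusters that $H_t$ does not leave, those containing the pins of such a thread are exactly those containing $U$.

This one thread crosses the boundary of $U$ at most twice between unsplit windows, and at most four more times for each split window. The number of consecutive pairs in threads that $U$ separates is thus at most

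$$\min\{\kappa,\,O(\mathrm{cap}(U)\log n)\}\cdot O(\mathrm{cap}(U)/\kappa+\log n)=O(\mathrm{cap}(U)\log^2n).$$

By Fact E, one unit can be routed between all these pairs with congestion $O(\log^5n)$. So $O(\log^8n)$ flow meets each vertex. Choose one flow path independently for each pair. By another Chernoff bound, some choice gives legs of load $O(\log^8n)$. ◁

Step 4 tries the level, size, bar length, and start vertices of this web. Lemmas 13 and 12 then produce an anchored cycle $(F,Z,S)$ of value

$$\frac{N^{1-\delta}f(\lambda)}{B^{O(1)}}\ \ge\ \frac{N^{\varepsilon-\delta}f(W)}{B^{O(1)}}\ \ge\ gf(W),$$

by item 1 and $N>M$. Since $C$ contains $S$, a tour through $S$ is found. The recorded plan has the required score, which completes the proof of Theorem 15. ∎

## 8 Applications

**Theorem 1 (restated).** *A cycle of length at least $L^{1-\varepsilon}$ can be found in randomized quasi-polynomial time.*

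*Proof.* Each call enumerates quasi-polynomially many choices, and uses Fact B with polylogarithmically many specified elements. Every call made by $\mathrm{Explore}$ has at most half as many vertices, so the recursion has depth $O(\log n)$. The total time is quasi-polynomial. Repeating the randomized subroutines makes all of them succeed with high probability.

Put $L_0=(gM^2)^{1/\varepsilon}$. If $L\ge L_0$, Theorem 15 gives length at least $f(L)\ge L^{1-2\varepsilon}$. Since $L_0$ is polylogarithmic, we can also enumerate all cycles of length at most $L_0$. Replacing $\varepsilon$ by $\varepsilon/2$ proves the theorem. ∎

**Theorem 2 (restated).** *The same guarantee holds for Longest Path.*

*Proof.* Given $s$ and $t$, add the edge $st$ if it is absent. If $L\ge2$, the 2-connected component containing this edge has a cycle of length $L+1$. Apply Theorem 1 there, with $\varepsilon/2$.

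If the returned cycle contains $st$, delete that edge. Otherwise join $s$ and $t$ to the cycle by two disjoint paths, and take the longer arc. This loses at most a factor of two, which suffices unless $L$ is bounded by a constant. Enumeration handles that case. For free ends, try all pairs $s,t$. ∎

The approximation ratio is at most $L^\varepsilon\le n^\varepsilon$, so taking $\varepsilon<\gamma$ proves **Corollary 3**.

**Theorem 4 (restated).** *Sufficiently tough graphs have cycles of length $\Omega(n^{1-\varepsilon})$.*

*Proof.* Take $t>\max(b_1,b_2)$, and assume $n$ is large. By a theorem of Win [25], every $1$-tough graph has a spanning tree of maximum degree at most three. Repeatedly cutting off subtrees of a fixed height gives $\Omega(n)$ disjoint paths, each consisting of $b_1$ blocks with $8b_2$ edges.

Mark all edges. Toughness excludes outcome (b) of Lemma 6, so Lemma 8 gives $\Omega(n/\log n)$ disjoint cycles of length at least $b_2$. Apply Lemma 9 with single vertices as tokens. Toughness forces $p=1$, so the returned cycle has length $\Omega((n/\log n)^{1-\delta/2})$. ∎

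## 9 Conclusion

In randomized quasi-polynomial time, undirected Longest Path can be approximated within every fixed positive power of $n$. Several questions remain.

1. Can length $L^{1-\varepsilon}$ be reached in polynomial time? Our logarithmic losses force us to guess polylogarithmically many vertices at a time.
2. Can the algorithm be derandomized? The main obstacle is Fact B with polylogarithmically many specified elements.
3. Where between $2^{\log^{1-\varepsilon}n}$ and $n^\varepsilon$ does the best ratio lie? Our constants grow very quickly as $\varepsilon$ decreases.
4. Does a similar result hold for the longest detours studied in [1]? Given that an $st$-path of length $\mathrm{dist}(s,t)+k$ exists, can one find an $st$-path of length at least $\mathrm{dist}(s,t)+k^{1-\varepsilon}$?

## Appendix A: Additional Related Work

**Joining cycles.** Combining recursively found paths and cycles is central to [6, 19, 20]. Segal and Verstraete [24] also join disjoint cycles by paths in tough graphs, and theirs is the closest work we know to Section 4. Lemma 6 is a form of the Gallai–Mader path-packing theorems. Minimizing the edges of a linkage outside a fixed subgraph, as in Lemma 10, is a standard device from Robertson and Seymour's work on graph minors.

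**Low congestion.** Webs resemble the grid-like minors of Reed and Wood and the low-congestion embeddings used in routing algorithms. Lemma 13 combines the recursive greedy method of Chekuri and Pál [11] with the exponential prices used in online routing. General results that add packing constraints to dynamic programs appear in [4].

**Above-guarantee approximation.** Fomin, Golovach, Sagunov, and Simonov [18] convert approximation algorithms for Longest Cycle into algorithms that approximate its excess over Dirac's bound. Question 4 of Section 9 asks for an analogue with $\mathrm{dist}(s,t)$ as the guarantee.

## Appendix B: Covering a Path by Cycles

*Proof of Lemma 5.* If an edge joins $R^-$ to $R^+$, one cycle suffices. Otherwise contract these subpaths to nonadjacent vertices $x$ and $y$, and let $R$ be the resulting $xy$-path. Cycles of the contracted graph lift to the original graph without losing edges.

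Find an inclusion-minimal set $E$ of edges outside $R$ such that $R\cup E$ has three internally disjoint $xy$-paths $A_1,A_2,A_3$. Orient these paths from $x$ to $y$.

A *jump* is a subpath of some $A_i$ that has its ends on $R$, but no edge or internal vertex on $R$. We claim that every jump goes forward along $R$. Delete one of its edges. By minimality, two vertices now separate $x$ from $y$, and they lie on the other two paths. So the start of the jump is in the component of $x$, and its end is in the component of $y$. Deleting two vertices leaves at most three intervals of $R$, the first containing $x$ and the last containing $y$. Hence the start precedes the end. It follows that each $A_i$ visits the components of $A_i\cap R$ in their order along $R$.

The edges of $R$ outside $\bigcup A_i$ form *rungs*: subpaths that meet $\bigcup A_i$ exactly at their ends. No rung has both ends on one $A_i$, since rerouting along it would make an edge of $E$ unnecessary.

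For each pair $i\ne j$, list the rungs between $A_i$ and $A_j$ in their order along $R$, and take either the odd-numbered or the even-numbered ones. A component of $A_i\cap R$ or $A_j\cap R$ meets at most two rungs, and these are consecutive along $R$. So the chosen rungs have distinct ends, which occur in the same order on $A_i$ and $A_j$. A zigzag path from $x$ to $y$ uses all of them, and the third path closes it into a cycle.

These six cycles, together with $A_1\cup A_2$ and $A_1\cup A_3$, cover $R$. ∎
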